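\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{parskip}
\usepackage{enumerate}
\usepackage{booktabs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{fact}{Fact}

\newcommand{\DD}{\mathsf{D}}
\newcommand{\RR}{\mathsf{R}}
\newcommand{\QQ}{\mathsf{Q}}
\newcommand{\td}{\mathrm{td}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\allowdisplaybreaks

\title{Optimal Power Laws for Local Search on General Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In black box local search, an algorithm knows a graph $G$ with $n$ vertices and must find a local minimum of an unknown function on the vertices by querying its values. Br\^anzei, Choo, and Recker proved randomized lower bounds of $\Omega(\sqrt n/\log n)$ on constant degree expanders, $\Omega(n^{1.5}/g)$ on graphs of vertex congestion $g$, and $\Omega((s/\Delta)^{1/4})$ on graphs of separation number $s$ and maximum degree $\Delta$. We obtain optimal versions of these bounds, for both randomized and quantum algorithms.

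On every $d$-regular graph of constant conductance, for every $d$, the randomized complexity is $\Theta(\sqrt{nd})$ and the quantum complexity is $\Theta(n^{1/3}d^{1/6})$. With $\kappa=n^2/g$, every graph requires $\Omega(\sqrt{\kappa\log\kappa}+\log n)$ randomized and $\Omega((\kappa\log\kappa)^{1/3}+\log n)$ quantum queries. This is best possible throughout the range $g=\Omega(n\log n)$. Every graph also requires $\Omega(\sqrt s)$ randomized and $\Omega(s^{1/3})$ quantum queries, and the same holds with treedepth in place of $s$.

As a consequence, the deterministic, randomized, and quantum query complexities of local search satisfy $\DD=O(\RR^2)$ and $\DD=O(\QQ^3)$ on every connected graph, with no logarithmic factors. Both relations are tight.
\end{abstract}

\tableofcontents

\section{Introduction}

The number of queries needed to find a local minimum depends on the graph that defines which solutions are neighbours. Two general algorithms are available. Divide and conquer \cite{LTT89} is deterministic and pays for the separators of the graph. Steepest descent from the best of a random sample \cite{Ald83} ignores separators and uses $O(\sqrt{n\Delta})$ queries, where $\Delta$ is the maximum degree. Its quantum version \cite{Aar06} uses $O(n^{1/3}\Delta^{1/6})$ queries. On a constant degree expander the three costs are of order $n$, $n^{1/2}$, and $n^{1/3}$.

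This paper asks: \emph{Is there any graph on which randomness saves more than a square root, or quantum queries save more than a cube root?} Santha and Szegedy \cite{SS04} showed that the savings are at most polynomial. Br\^anzei, Choo, and Recker \cite{BCR23} determined the randomized complexity on constant degree expanders up to a factor of $\log n$, by means of a lower bound in terms of congestion.

We show that the answer is no, up to constant factors. We also find the exact order of both complexities on regular expanders of any degree, and the optimal dependence on congestion and separation number.

\paragraph{Roadmap to the paper.}
Section~\ref{sec:model} has the definitions, Section~\ref{sec:contrib} the results, and Section~\ref{sec:related} the related work. Section~\ref{sec:method} states our lower bound method and applies it to expanders; the method is proved in Appendix~\ref{app:method}. Sections~\ref{sec:cong} and~\ref{sec:td} outline the bounds via congestion and treedepth, whose complete proofs are in Appendices~\ref{app:cong} and~\ref{app:td}. The known results that we use are listed in Appendix~\ref{app:prior}.

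\section{Model}\label{sec:model}

Throughout, $G=(V,E)$ is a connected simple undirected graph with $n\ge2$ vertices and maximum degree $\Delta$. An algorithm knows $G$ and can query a function $f:V\to\mathbb R$. It must output a \emph{local minimum}, that is, a vertex with no neighbour of smaller value. Logarithms are to base $2$. Implied constants are absolute unless we say otherwise. Powers of two include $1$, and disjoint paths are vertex-disjoint.

\paragraph{Query complexity.}
We write $\DD(G)$ for the deterministic query complexity. As in \cite{BCR23}, the randomized complexity $\RR(G)$ counts expected queries on the worst input, for algorithms that succeed with probability at least $9/10$ on every input.

In the quantum model, $f$ takes integer values of an arbitrary known bit length. A query maps $|v,a,z\rangle$ to $|v,a\oplus f(v),z\rangle$, and the output is obtained by measuring the first register. The quantum complexity $\QQ(G)$ is the number of queries needed for success probability $2/3$.

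\paragraph{Congestion.}
Choose a path from $u$ to $v$ for each of the $n^2$ ordered pairs $(u,v)$, and consider the largest number of these paths that contain a common vertex. The \emph{vertex congestion} $g$ is the minimum of this number over all choices. We put $\kappa=n^2/g$, so that $1\le\kappa\le n$.

\paragraph{Separation number.}
For $A\subseteq H\subseteq V$, let $\delta_H(A)$ be the set of vertices of $H\setminus A$ with a neighbour in $A$. The \emph{separation number} is\footnote{The boundary is taken inside $H$, as in the separation number appendix of \cite{BCR23}.}
\[
s=\max_{H\subseteq V,\ |H|\ge2}\ \ \min_{A\subseteq H,\ |H|/4\le|A|\le3|H|/4}|\delta_H(A)|.
\]

\paragraph{Treedepth.}
An \emph{elimination forest} for $H\subseteq V$ is a rooted forest on $H$ such that each edge of $G[H]$ joins a vertex to one of its ancestors. Its height is the largest number of vertices on a path from a root to a leaf. The \emph{treedepth} $\td(H)$ is the least possible height, and $\td(G)=\td(V)$. Treedepth is monotone under inclusion, equals the maximum over the components, and satisfies $\td(H\setminus Z)\ge\td(H)-|Z|$. It is larger than the treewidth. We call a nonempty set $H$ \emph{connected} if $G[H]$ is connected. In that case every elimination forest is a tree.

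\paragraph{Expanders.}
The graph is a \emph{$\beta$-expander} if at least $\beta|S|$ edges leave each set $S$ of at most $n/2$ vertices. A $d$-regular graph has \emph{conductance at least $\phi$} if it is a $\phi d$-expander.

\section{Our contributions}\label{sec:contrib}

Table~\ref{tab} compares our lower bounds with the earlier ones.

\begin{table}[h]
\centering\small
\begin{tabular}{lllll}
\toprule
&\multicolumn{2}{c}{Randomized}&\multicolumn{2}{c}{Quantum}\\
&\cite{BCR23}&Here&\cite{SS04,BR24b}&Here\\
\midrule
Constant degree expanders&$\sqrt n/\log n$&$\sqrt n$&$n^{1/4}/\sqrt{\log n}$&$n^{1/3}$\\
Congestion, $\kappa=n^2/g$&$\kappa/\sqrt n$&$\sqrt{\kappa\log\kappa}$&$\sqrt\kappa/n^{1/4}$&$(\kappa\log\kappa)^{1/3}$\\
Separation number&$(s/\Delta)^{1/4}$&$\sqrt s$&$(s/\Delta)^{1/8}/\log n$&$s^{1/3}$\\
\bottomrule
\end{tabular}
\caption{Lower bounds for local search, up to constant factors.}\label{tab}
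\end{table}

\subsection{A method based on last visits}

Our hard inputs hide the local minimum at the end of a random walk. Theorem~\ref{thm:method} turns one statistic of this walk into both a randomized and a quantum lower bound. The statistic is the probability, given the walk so far, that a specified vertex is visited at least $t$ steps from now. The walk may intersect itself and need not be a Markov chain.

\subsection{Lower bounds via congestion}

\begin{theorem}\label{thm:cong}
Let $G$ have vertex congestion $g$, and let $\kappa=n^2/g$. Then
\[
\RR(G)=\Omega\bigl(\sqrt{\kappa\log\kappa}+\log n\bigr)\qquad\text{and}\qquad\QQ(G)=\Omega\bigl((\kappa\log\kappa)^{1/3}+\log n\bigr).
\]
\end{theorem}

The bound $n^{1.5}/g=\kappa/\sqrt n$ of \cite{BCR23} is at most $\sqrt\kappa$. It becomes trivial at $g=n^{1.5}$, where Theorem~\ref{thm:cong} gives $\Omega(n^{1/4}\sqrt{\log n})$. For $g=\Omega(n\log n)$, a range that contains all bounded degree graphs, no better bound in terms of $n$ and $g$ is possible.

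\begin{proposition}\label{prop:tight}
Let $\kappa\ge2$ and $n\ge\kappa\log\kappa$. There is a bounded degree graph $G$ on $n$ vertices with congestion $O(n^2/\kappa)$ such that $\RR(G)=O(\sqrt{\kappa\log\kappa}+\log n)$ and $\QQ(G)=O((\kappa\log\kappa)^{1/3}+\log n)$.
\end{proposition}

We make no claim of optimality for $g=o(n\log n)$.

\subsection{Lower bounds via treedepth and separation number}

Our main result is the following.

\begin{theorem}\label{thm:td}
For every connected graph $G$, we have $\RR(G)=\Omega\bigl(\td(G)^{1/2}\bigr)$ and $\QQ(G)=\Omega\bigl(\td(G)^{1/3}\bigr)$.
\end{theorem}

\begin{corollary}\label{cor:sep}
If $G$ has separation number $s$, then $\RR(G)=\Omega(\sqrt s)$ and $\QQ(G)=\Omega(s^{1/3})$.
\end{corollary}

Treedepth accounts for all the levels of divide and conquer, whereas the separation number accounts for only one. This allows us to compare the three models without losing a factor of $\log n$.

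\begin{theorem}\label{thm:relation}
For every connected graph $G$,
\[
\DD(G)=O\bigl(\RR(G)^2\bigr)\qquad\text{and}\qquad\DD(G)=O\bigl(\QQ(G)^3\bigr).
\]
Both relations are tight on constant degree regular expanders.
\end{theorem}

Theorem~\ref{thm:td} and Corollary~\ref{cor:sep} are tight on the same graphs.

\subsection{Expanders and Cayley graphs}

Either of Theorems~\ref{thm:cong} and~\ref{thm:td} settles constant degree expanders. A direct application of the method also handles growing degree.

\begin{theorem}\label{thm:exp}
Let $G$ be $d$-regular with conductance at least $\phi>0$. Then
\[
\RR(G)=\Theta\bigl(\sqrt{nd}\bigr)\qquad\text{and}\qquad\QQ(G)=\Theta\bigl(n^{1/3}d^{1/6}\bigr),
\]
where the implied constants depend only on $\phi$.
\end{theorem}

\begin{corollary}\label{cor:more}
If $G$ is a $\beta$-expander, then $\RR(G)=\Omega((\beta n/\Delta)^{1/2})$ and $\QQ(G)=\Omega((\beta n/\Delta)^{1/3})$. If $G$ is an undirected Cayley graph, then $\RR(G)=\Omega((n/\mathrm{diam}(G))^{1/2})$ and $\QQ(G)=\Omega((n/\mathrm{diam}(G))^{1/3})$.
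\end{corollary}

The corresponding randomized bounds in \cite{BCR23} are $\Omega(\beta\sqrt n/(\Delta\log^2n))$ and $\Omega(\sqrt n/\mathrm{diam}(G))$.

\section{Related work}\label{sec:related}

Aldous \cite{Ald83} introduced hard inputs based on random walks, for the hypercube. Llewellyn, Tovey, and Trick \cite{LTT89} described the deterministic complexity in terms of vertex cuts. Aaronson \cite{Aar06} brought adversary methods to the problem. Zhang \cite{Zha09} then obtained tight randomized and quantum bounds for the hypercube and for high dimensional grids, and Sun and Yao \cite{SY09} treated low dimensional grids.

For general graphs, Santha and Szegedy \cite{SS04} proved the separation number bound in Table~\ref{tab} and the upper bound $O((s+\Delta)\log n)$. They deduced $\DD=O(\QQ^{19})$, confirming Aaronson's conjecture of a polynomial relation. Theorem~\ref{thm:relation} gives the optimal exponent. Dinh and Russell \cite{DR10} studied vertex transitive graphs.

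The closest work is that of Br\^anzei, Choo, and Recker \cite{BCR23} and its two sequels. In \cite{BR24a}, Br\^anzei and Recker give a bound in terms of mixing time, which is again $\Omega(\sqrt n/\log n)$ on expanders. In \cite{BR24b} they prove the quantum congestion bound in Table~\ref{tab}, and pose the problem of closing the gap between $n^{1/4}/\sqrt{\log n}$ and $n^{1/3}$ on constant degree expanders. A recent report \cite[Section 10.33.40]{Sen26} announces $\QQ=\Theta(n^{1/3})$ for two constant degree families: random regular graphs, and Ramanujan graphs of large girth. Theorem~\ref{thm:exp} closes the gap for all regular expanders. Br\^anzei, Panageas, and Paparas \cite{BPP26} study general graphs when the number of rounds is limited.

\subsection{Comparison with prior techniques}

The staircase functions we use are standard \cite{Aar06}. Joining random milestones by paths of low congestion is the construction of \cite{DR10,BCR23}, and simple random walks on expanders were used in \cite{BR24a}. A single phase of our congestion construction is the spanning tree distribution of \cite{BPP26}. The $\Omega(\log n)$ term that it yields is a form of the ordered search bound, and we do not regard that term as new.

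Zhang \cite{Zha09} expressed lower bounds for product graphs through the $t$-step probabilities of a walk and their square roots, using one factor of the product as a clock. Theorem~\ref{thm:method} is in the same spirit but needs no clock. Its quantum part is a spectral adversary argument \cite{BSS03} in which individual blocks are estimated as in the hybrid method \cite{BBBV97}. Its progress measure weights pairs of walks by their common prefix, as do \cite{Aar06,Zha09,BCR23}.

The treedepth bound uses Reed's passage from brambles to well-linked sets \cite{Ree97}, and region growing \cite{LR99} with a loss logarithmic in the size of the regions (compare \cite{ENRS99}). The usual tools for routing in well-linked sets \cite{LR99,KRV09} lose logarithmic factors, which Lemma~\ref{lem:chain} avoids by accepting slower mixing. Lemma~\ref{lem:structure} is related to the theorem that large treedepth forces either large treewidth or a subcubic subtree of large treedepth \cite{CNP21}. We need a version that combines width and depth.

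\section{A method based on last visits}\label{sec:method}

The \emph{staircase function} of a walk $(v_0,\dots,v_N)$ is
\[
f(v)=\begin{cases}-\max\{i:v_i=v\}&\text{if $v$ lies on the walk,}\\ \dist(v_0,v)&\text{otherwise.}\end{cases}
\]
Its only local minimum is $v_N$. Indeed, a vertex off the walk has a smaller neighbour on a shortest path to $v_0$, and the last occurrence of any $v\ne v_N$ on the walk is followed by a smaller vertex.

\begin{definition}[Random staircase]
A \emph{random staircase with $L\ge1$ steps} consists of random variables $\xi_1,\dots,\xi_L$ with finite ranges, together with walks $S_1,\dots,S_L$ called \emph{steps}. The walk $S_i$ is determined by $\xi_1,\dots,\xi_i$ and may have any length, including zero. The walk $S_1$ starts at a fixed vertex $v_0$, and each later step starts where the preceding one ends.
\end{definition}

Let $\cF_j$ be the $\sigma$-field generated by $\xi_1,\dots,\xi_j$. Step $i$ \emph{visits} $v$ if $v$ occurs in $S_i$ at a position other than the first. By convention, step $L$ always visits the final vertex as well. Let $\tau(v)$ be the last step that visits $v$, or $0$ if there is none.

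Let $f_j$ be the staircase function of $(v_0)\circ S_1\circ\dots\circ S_j$. The input given to the algorithm is $f=f_L$. Note that
\begin{equation}\label{eq:settled}
\tau(v)\le j\quad\Longrightarrow\quad f(v)=f_j(v).
\end{equation}

\begin{definition}[Profile]
For $1\le t\le L$, let $h(t)$ be the largest value of $\Pr[\tau(v)\ge j+t\mid\cF_j]$ over all $v\in V$, all $0\le j\le L-t$, and all outcomes of $\xi_1,\dots,\xi_j$. The nonincreasing function $h$ is the \emph{profile} of the staircase.
\end{definition}

\begin{theorem}\label{thm:method}
Suppose $G$ has a random staircase with $L$ steps and profile $h$. Put
\[
\Sigma_R=\sum_k\sqrt{k\,h(k)}\qquad\text{and}\qquad\Sigma_Q=\sum_kk\sqrt{h(k)},
\]
where $k$ ranges over the powers of two up to $L$. Then $\RR(G)=\Omega(L/\Sigma_R^2)$ and $\QQ(G)=\Omega(L/\Sigma_Q)$.
\end{theorem}

All our applications use the following special case.

\begin{corollary}\label{cor:method}
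Suppose $\ell\ge1$ and $h(t)\le\eps_1t^{-3}+\eps_22^{-t/\ell}$ for all $t\le L$. Then
\[
\RR(G)=\Omega\Bigl(\frac{L}{\eps_1+\eps_2\ell}\Bigr)\qquad\text{and}\qquad\QQ(G)=\Omega\Bigl(\frac{L}{\sqrt{\eps_1+\eps_2\ell^2}}\Bigr).
\]
\end{corollary}
\begin{proof}
For $c\in\{1/2,1\}$, summing over powers of two gives $\sum_kk^{c-3/2}=O(1)$ and $\sum_kk^c2^{-k/(2\ell)}=O(\ell^c)$. Hence $\Sigma_R=O(\sqrt{\eps_1}+\sqrt{\eps_2\ell})$ and $\Sigma_Q=O(\sqrt{\eps_1}+\ell\sqrt{\eps_2})$.
\end{proof}

\subsection{Application to regular expanders}

\begin{proof}[Proof of Theorem~\ref{thm:exp}]
The upper bounds are in Fact~\ref{fact:upper}. For the lower bounds, let each step be one move of the simple random walk. We cannot make the walk lazy, since we need transition probabilities of order $1/d$. Negative eigenvalues therefore need some care.

Let $P$ be the transition matrix, with eigenvalues $1=\mu_1\ge\mu_2\ge\dots\ge\mu_n$ and orthonormal eigenvectors $e_i$. By Fact~\ref{fact:cheeger}, $\mu_2\le\theta:=1-\phi^2/2$. Define $a_t(u)=\sum_i|\mu_i|^te_i(u)^2$. This is nonincreasing in $t$, and $a_2(u)=P^2(u,u)=1/d$. For odd $t\ge3$,
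\[
a_t(u)\le a_t(u)+P^t(u,u)=2\sum_{i:\,\mu_i>0}\mu_i^te_i(u)^2\le\frac2n+\frac{2\theta^{t-2}}d.
\]
Cauchy--Schwarz gives $P^t(u,v)\le\sqrt{a_t(u)a_t(v)}$, and also $P^t(u,v)\le1/d$ for $t=1,2$. Therefore $P^t(u,v)\le2/n+2\theta^{t-3}/d$ for all $t\ge1$. A union bound over the steps gives
\[
h(t)=O\bigl(t^{-3}/d+L/n\bigr),
\]
with a constant depending on $\phi$. Corollary~\ref{cor:method} with $\ell=L$ yields
\[
\RR(G)=\Omega\Bigl(\frac L{1/d+L^2/n}\Bigr)\qquad\text{and}\qquad\QQ(G)=\Omega\Bigl(\frac L{\sqrt{1/d+L^3/n}}\Bigr).
\]
Take $L=\lceil(n/d)^{1/2}\rceil$ in the first bound and $L=\lceil(n/d)^{1/3}\rceil$ in the second.
\end{proof}

\section{Lower bound via congestion}\label{sec:cong}

We outline the proof of Theorem~\ref{thm:cong}. The details are in Appendix~\ref{app:cong}.

\paragraph{Milestones.}
Join $m$ independent uniform milestones by paths of congestion $g$, and count each path as one step. Every step after the next one contains a given vertex with probability at most $1/\kappa$, so $h(t)\le m/\kappa$ for $t\ge2$. This already gives $\RR(G)=\Omega(\sqrt\kappa)$.

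\paragraph{Dividing each path into $\log\kappa$ steps.}
By the minimax theorem, we may assume that the paths leaving a milestone form a random spanning tree. We list the tree in preorder and reveal the position of the next milestone one bit at a time. The descendants of a vertex form an interval, so whether that vertex lies on the path is usually decided within a few more bits. The number of steps grows by a factor of $\log\kappa$, and the profile gains only an exponentially decaying term.

\section{Lower bound via treedepth and separation number}\label{sec:td}

We outline the proof of Theorem~\ref{thm:td}. The details are in Appendix~\ref{app:td}.

\paragraph{Walking in one well-linked set.}
In a well-linked set of size $w$, each vertex can spread a unit of flow over $2^r$ destinations with total congestion $O(r)$. We use the flow of scale $r$ with probability $r^{-3}$. The resulting Markov chain has constant congestion, and its $t$-step probabilities are at most $1/w+O(t^{-4})$. This is enough for a staircase with $\sqrt w$ steps.

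\paragraph{Nesting.}
Roughly, a well-linked set has rank $b+1$ if, after any $w/4$ vertices are deleted, its main component still contains two disjoint well-linked structures of rank $b$. From a set of rank $b$, a walk can pass through $b$ well-linked sets in turn. Each passage halves the chance that a given vertex can still be reached. This gives $\RR(G)=\Omega(b\sqrt w)$.

\paragraph{Wrapping up.}
Let $b_w$ be the largest rank at size $w$. We prove $\td(G)\le4\sum_ww\,b_w$, where $w$ ranges over the powers of two. Since $b_w=O(\RR(G)/\sqrt w)$, the nonzero terms are dominated by a geometric series with sum $O(\RR(G)^2)$. The quantum case is the same, with $w^{1/3}$ in place of $\sqrt w$.

\appendix

\section{Theorems from prior work}\label{app:prior}

Besides Menger's theorem and the minimax theorem, we use the following results.

\begin{fact}[\cite{Ald83,Aar06}]\label{fact:upper}
We have $\RR(G)=O(\sqrt{n\Delta})$ and $\QQ(G)=O(n^{1/3}\Delta^{1/6})$. We also have $\RR(G)=\Omega(\Delta)$ and $\QQ(G)=\Omega(\sqrt\Delta)$.
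\end{fact}

\begin{fact}[Cheeger's inequality; see \cite{LP17}]\label{fact:cheeger}
On a regular graph of conductance at least $\phi$, the second largest eigenvalue of the simple random walk is at most $1-\phi^2/2$.
\end{fact}

\begin{fact}[\cite{BFU99,DR10}, in the form given in \cite{BCR23}]\label{fact:cong}
A $d$-regular $\beta$-expander with constant $d$ and $\beta$ has vertex congestion $O(n\log n)$. An undirected Cayley graph has vertex congestion at most $(\mathrm{diam}(G)+1)n$.
\end{fact}

\begin{fact}[Gammoids and Edmonds' matroid polytope theorem; see \cite{Sch03}]\label{fact:gammoid}
Let $T\subseteq B\subseteq V$. Call $I\subseteq B$ independent if it is the set of last vertices of a family of disjoint paths in $G[B]$ that start in $T$. These sets form a matroid. Its rank function $\rho$ is submodular, and $\rho(S)$ is the least size of a set that meets every path from $T$ to $S$ in $G[B]$. A vector $x\in\mathbb R_{\ge0}^B$ is a convex combination of indicator vectors of independent sets if and only if $\sum_{v\in S}x(v)\le\rho(S)$ for all $S\subseteq B$.
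\end{fact}

\section{Proof of the method}\label{app:method}

In this section we prove Theorem~\ref{thm:method}. For $u\ne u'$, the functions $\dist(u,\cdot)$ and $\dist(u',\cdot)$ have no common local minimum. Hence $\RR(G)\ge4/5$ and $\QQ(G)\ge1$, and additive constants in the number of queries are harmless.

\subsection{Basic definitions}

For a power of two $k$, put $\varphi_k(j)=k\lceil j/k\rceil+k$. The \emph{scale} of a pair $0\le j<i\le L$ is the largest power of two $k$ with $\varphi_k(j)\le i$. The \emph{anchor} of the pair is $a=k\lceil j/k\rceil$.

Since $\varphi_k(j)$ increases with $k$, the scale is $k$ exactly when $\varphi_k(j)\le i<\varphi_{2k}(j)$. If $a$ is a multiple of $k$ and $a-k<j\le a$, then $\varphi_k(j)=a+k$ and $\varphi_{2k}(j)=\varphi_{2k}(a)\le a+3k$. So the pairs $(j,i)$ with scale $k$ and anchor $a$ form a product set $J_{k,a}\times I_{k,a}$, where
\begin{equation}\label{eq:rect}
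J_{k,a}\subseteq(a-k,\,a]\qquad\text{and}\qquad I_{k,a}\subseteq[a+k,\,a+3k).
\end{equation}
At most $L/k$ anchors occur at scale $k$, because $0\le a\le L-k$.

\subsection{Proof of the randomized bound}

Take an optimal randomized algorithm and stop it if it exceeds $10\RR(G)$ queries. By Markov's inequality, it still succeeds with probability at least $4/5$. Let it query its output, pad the number of queries, and fix its coins in the best way. We obtain a deterministic algorithm that makes exactly $q\le10\RR(G)+1$ queries on every function, and that queries the final vertex of the staircase with probability at least $4/5$.

Let $u_1,\dots,u_q$ be its queries on $f$. Put $\tau_0=0$ and $\tau_\nu=\max\{\tau(u_1),\dots,\tau(u_\nu)\}$. The final vertex has $\tau=L$, so
\begin{equation}\label{eq:progress}
\Ex[\tau_q]\ge4L/5.
\end{equation}
Call $\nu$ a \emph{jump} if $\tau_\nu>\tau_{\nu-1}$, and give it the scale and anchor of the pair $(\tau_{\nu-1},\tau_\nu)$. By \eqref{eq:rect}, a jump of scale $k$ has $\tau_\nu-\tau_{\nu-1}<4k$, and successive jumps of scale $k$ have strictly increasing anchors.

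\paragraph{Each jump forces an unlikely event.}
Fix $k$. Let $\mathcal E(a,\nu)$ be the event that the $\nu$-th query of the algorithm, \emph{when run on $f_a$}, is visited by a step with index in $[a+k,a+3k)$. That query is $\cF_a$-measurable, so $\Pr[\mathcal E(a,\nu)\mid\cF_a]\le h(k)$. Moreover, $\mathcal E(a,\nu)\in\cF_{\min\{a+3k,L\}}$.

Suppose $\nu$ is a jump with scale $k$ and anchor $a$. Then $\tau_{\nu-1}\le a$, so by \eqref{eq:settled} the first $\nu-1$ answers on $f$ and on $f_a$ agree. Hence the $\nu$-th query on $f_a$ is $u_\nu$. Since $\tau(u_\nu)=\tau_\nu\in[a+k,a+3k)$, the event $\mathcal E(a,\nu)$ holds.

\paragraph{Counting the jumps.}
Fix $c\in\{0,1,2\}$, and let $N$ be the number of jumps of scale $k$ whose anchor satisfies $a/k\equiv c\pmod3$. If $N\ge r$, then there are indices $\nu_1<\dots<\nu_r$ and anchors $a_1<\dots<a_r$, spaced at least $3k$ apart, such that all the events $\mathcal E(a_i,\nu_i)$ hold. For fixed indices and anchors, conditioning successively shows that this has probability at most $h(k)^r$. With $x=e^2qLh(k)/k$, we get
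\[
\Pr[N\ge r]\le\binom qr\binom{\lfloor L/k\rfloor}rh(k)^r\le\Bigl(\frac x{r^2}\Bigr)^r.
\]
Therefore
\[
\Ex[N]\le\sum_{r\ge1}\min\{1,x/r^2\}\le\int_0^\infty\min\{1,x/r^2\}\,dr=2\sqrt x.
\]

\paragraph{Combining the bounds.}
Summing over $c$ and $k$ gives
\[
\Ex[\tau_q]\le\sum_k3\cdot4k\cdot2e\sqrt{qLh(k)/k}=24e\sqrt{qL}\;\Sigma_R.
\]
Together with \eqref{eq:progress}, this yields $q\ge L/(30e\Sigma_R)^2$.\qed

\subsection{Proof of the quantum bound}

Consider an algorithm with $q$ queries. We regard its state as a function $\psi$ of $\xi=(\xi_1,\dots,\xi_L)$, and use the inner product $\Ex\langle\psi(\xi),\psi'(\xi)\rangle$ on such functions. Conditional expectation given $\cF_j$ is an orthogonal projection $E_j$, and $E_L=\mathrm{Id}$. The operators $M_0=E_0$ and $M_i=E_i-E_{i-1}$ are mutually orthogonal projections with sum $\mathrm{Id}$. Our progress measure is $\langle\psi,\Gamma\psi\rangle$, where
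\[
\Gamma=\sum_{j=0}^{L-1}E_j=\sum_{i=0}^L(L-i)M_i.
\]

Let $\Pi_v$ project the first register onto $v$. Given events $(\mathcal A_v)_{v\in V}$, let $\Pi=\sum_v\mathbf 1_{\mathcal A_v}\Pi_v$, which is an orthogonal projection. If $\psi$ is $\cF_j$-measurable, then $\|\Pi\psi\|^2=\Ex\sum_v\Pr[\mathcal A_v\mid\cF_j]\,\|\Pi_v\psi(\xi)\|^2$. Consequently,
\begin{equation}\label{eq:hybrid}
\Pr[\mathcal A_v\mid\cF_j]\le\eta\ \text{ for all }v\quad\Longrightarrow\quad\|\Pi E_j\|=\|E_j\Pi\|\le\sqrt\eta.
\end{equation}

\paragraph{Step (a): the initial value.}
The initial state does not depend on $\xi$, so the measure starts at $L$. Unitaries that do not depend on the input commute with each $E_j$ and leave the measure unchanged.

\paragraph{Step (b): the final value.}
Let $\psi$ be the final state, and let $\mathcal A_v$ be the event that the staircase ends at $v$. This event implies $\tau(v)=L$. Correctness gives $\|(\mathrm{Id}-\Pi)\psi\|^2\le1/3$. By \eqref{eq:hybrid},
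\[
\|E_j\psi\|^2\le\|E_j\psi\|\le1/\sqrt3+\sqrt{h(L-j)}.
\]
Since $h$ is nonincreasing, $\sum_{t=1}^L\sqrt{h(t)}\le\Sigma_Q$. So the final value is at most $L/\sqrt3+\Sigma_Q$.

\paragraph{Step (c): one query.}
Let $U$ and $U_j$ be the query operators of $f$ and $f_j$. They are unitary and self-adjoint. A query changes the measure by at most $\|U\Gamma-\Gamma U\|$, and
\[
U\Gamma-\Gamma U=X-X^*,\qquad\text{where }X=\sum_{j<i}(i-j)M_iUM_j.
\]
Fix a scale $k$ and an anchor $a$, and now let $\mathcal A_v=\{\tau(v)\ge a+k\}$. By \eqref{eq:settled}, $U-U_{a+k-1}=(U-U_{a+k-1})\Pi$. Also $(\mathrm{Id}-E_{a+k-1})U_{a+k-1}E_a=0$, since $f_{a+k-1}$ is $\cF_{a+k-1}$-measurable. Hence \eqref{eq:hybrid} gives
\[
\|(\mathrm{Id}-E_{a+k-1})UE_a\|\le2\sqrt{h(k)}.
\]
By \eqref{eq:rect}, the operator $Y=\bigl(\sum_{i\in I_{k,a}}M_i\bigr)U\bigl(\sum_{j\in J_{k,a}}M_j\bigr)$ obeys the same norm bound. The terms of $X$ with scale $k$ and anchor $a$ add up to
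\[
X_{k,a}=\Bigl(\sum_{i\in I_{k,a}}(i-a)M_i\Bigr)Y+Y\Bigl(\sum_{j\in J_{k,a}}(a-j)M_j\Bigr),
\]
so $\|X_{k,a}\|\le(3k+k)\|Y\|\le8k\sqrt{h(k)}$.

Fix $k$ and the parity of $a/k$. Then the sets $I_{k,a}$ are pairwise disjoint, and so are the sets $J_{k,a}$. Thus the norm of the sum of these operators $X_{k,a}$ is the maximum of their norms. It follows that $\|X\|\le16\Sigma_Q$, and one query changes the measure by at most $32\Sigma_Q$.

\paragraph{Combining the steps.}
We have $32q\Sigma_Q\ge(1-1/\sqrt3)L-\Sigma_Q$, and so $q+1\ge L/(80\Sigma_Q)$.\qed

\section{Lower bound via congestion}\label{app:cong}

\subsection{Basic definitions for congestion}

Lemma~\ref{lem:trees} below provides, for each $u\in V$, a random spanning tree $\mathcal T_u$ rooted at $u$ with the following property. Let $q_v(u)$ be the probability that $v$ lies on the path in $\mathcal T_u$ from $u$ to an independent uniform vertex. Then
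\begin{equation}\label{eq:trees}
\sum_{u\in V}q_v(u)\le n/\kappa\qquad\text{for all }v\in V.
\end{equation}

Fix integers $m\ge1$ and $1\le r\le\log n$. Let $\mathcal I_0=\{[n]\}$, and obtain $\mathcal I_{i+1}$ by splitting each interval of $\mathcal I_i$ in two as evenly as possible. For $i<r$, the intervals of $\mathcal I_i$ have between $n/2^{i+1}$ and $2n/2^i$ elements.

\begin{definition}[Staircase; congestion version]\label{def:cong}
The staircase has $m$ \emph{phases} of $r$ steps each, so $L=mr$. A phase that starts at $u$ draws a fresh copy of $\mathcal T_u$, labels its vertices by $[n]$ in preorder, and draws an independent uniform label $N\in[n]$. For $i<r$, let $I_i$ be the interval of $\mathcal I_i$ that contains $N$, and let $I_r=\{N\}$.

Step $i$ of the phase reveals $I_i$, and step $1$ also reveals the tree; these are the variables $\xi$. Step $i$ walks down the tree from the lowest common ancestor of $I_{i-1}$ to that of $I_i$.
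\end{definition}

Thus a phase follows the tree path from $u$ to the vertex labelled $N$. This vertex is uniform given the earlier phases.

\subsection{Proof of the congestion lower bound}

\begin{proof}[Proof of Theorem~\ref{thm:cong}]
First take $m=1$ and $r=\lfloor\log n\rfloor$. By Lemma~\ref{lem:congprofile}, $h(t)=O(2^{-t})$. Corollary~\ref{cor:method} shows that $\RR(G)$ and $\QQ(G)$ are $\Omega(\log n)$. This proves the theorem when $\kappa<2$.

Now let $\kappa\ge2$ and $r=\lfloor\log\kappa\rfloor$. By Lemma~\ref{lem:congprofile}, $h(t)=O(2^{-t/2}+m/\kappa)$. Corollary~\ref{cor:method} with $\ell=mr$ gives
\[
\RR(G)=\Omega\Bigl(\frac{mr}{1+m^2r/\kappa}\Bigr)\qquad\text{and}\qquad\QQ(G)=\Omega\Bigl(\frac{mr}{\sqrt{1+m^3r^2/\kappa}}\Bigr).
\]
Take $m=\lceil(\kappa/r)^{1/2}\rceil$ and $m=\lceil(\kappa/r^2)^{1/3}\rceil$, respectively. Since $\kappa/r^2\ge2^r/r^2\ge8/9$, rounding costs only a constant factor. The resulting bounds are $\Omega((\kappa r)^{1/2})$ and $\Omega((\kappa r)^{1/3})$.
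\end{proof}

\subsection{Helper lemmas}

\begin{lemma}\label{lem:trees}
There are random rooted spanning trees $(\mathcal T_u)_{u\in V}$ that satisfy \eqref{eq:trees}.
\end{lemma}
\begin{proof}
A choice of one spanning tree for each root determines a path for each ordered pair. Let $c(v)$ be the number of these paths that contain $v$.

Let $\alpha$ be a probability vector on $V$. Give the edge $xy$ length $(\alpha(x)+\alpha(y))/2$, and choose a shortest path tree for each root. Each tree path from the root then has the least total vertex weight among paths with the same ends. Comparing with a system of paths of congestion $g$ gives $\sum_v\alpha(v)c(v)\le g$.

By the minimax theorem, there is a random choice of trees with $\Ex[c(v)]\le g$ for all $v$. Finally, $\sum_uq_v(u)=\Ex[c(v)]/n\le g/n=n/\kappa$.
\end{proof}

\begin{lemma}\label{lem:congprofile}
Consider the staircase of Definition~\ref{def:cong}. If $m=1$, then $h(t)=O(2^{-t})$. If $2^r\le\kappa$, then $h(t)=O(2^{-t/2}+m/\kappa)$.
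\end{lemma}
\begin{proof}
Fix $v$, a time $j=(p-1)r+i_0$ with $0\le i_0<r$, and $t\le L-j$. Condition on $\cF_j$ and on the tree of phase $p$. The label $N$ of phase $p$ is then uniform on $I_{i_0}$. So this phase ends at any given vertex with probability at most $2^{i_0+1}/n$. We bound the four ways in which $v$ can be visited by a step with index at least $j+t$.

\emph{(i) By the walk in phase $p$.} The labels of $v$ and its descendants form an interval $J$. Call an interval \emph{cut} if it meets $J$ but is not contained in $J$. Each partition $\mathcal I_i$ has at most two cut intervals. If step $i$ of the phase walks into $v$, then $I_i\subseteq J$ and $I_{i-1}\not\subseteq J$, so all of $I_0,\dots,I_{i-1}$ are cut. A visit with $i\ge i_0+t$ therefore requires $I_{i_0+t-1}$ to be cut. This has probability at most
\[
2\cdot\frac{2n}{2^{i_0+t-1}}\cdot\frac{2^{i_0+1}}n=2^{4-t}.
\]

\emph{(ii) As the final vertex.} If $p=m$, then $t\le r-i_0$, and the probability is at most $2^{i_0+1}/n\le2^{1-t}$. If $p<m$, it is $1/n\le1/\kappa$.

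For $m=1$ there are no other cases. From now on, assume $2^r\le\kappa$.

\emph{(iii) By the walk in phase $p+1$.} Suppose $r-i_0\ge t/2$. By \eqref{eq:trees}, the phase contains $v$ with probability at most $2^{i_0+1}/\kappa\le2^{1-t/2}$. Suppose instead that $r-i_0<t/2$. Then the visit must occur at a step $i\ge t/2$ of phase $p+1$. By (i), applied at the start of that phase, this has probability at most $2^{4-t/2}$.

\emph{(iv) By the walk in a later phase.} Such a phase starts at a uniform vertex. By \eqref{eq:trees}, it contains $v$ with probability at most $1/\kappa$. There are fewer than $m$ such phases.
\end{proof}

\subsection{Optimality of the bound}

\begin{proof}[Proof of Proposition~\ref{prop:tight}]
Take a constant degree regular expander on $k=\Theta(\kappa\log\kappa)$ vertices, with $2\le k\le n$. Attach a pendant path, possibly empty, to each of its vertices. Choose the lengths as equal as possible so that there are $n$ vertices in total.

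Route between different pendant paths through the expander, using Fact~\ref{fact:cong}. The congestion is
\[
O\bigl((n/k)^2\,k\log k+n\cdot n/k\bigr)=O(n^2/\kappa).
\]

To solve local search, first find a local minimum $z$ of $f$ restricted to the expander, using Fact~\ref{fact:upper}. If $z$ is not a local minimum of $G$, then $f$ decreases along the first edge of its pendant path. Binary search then finds, in $O(\log n)$ queries, a vertex of that path which is smaller than its predecessor and has no smaller successor.
\end{proof}

\section{Lower bound via treedepth and separation number}\label{app:td}

\subsection{Basic definitions for treedepth}

In this section, $w$ is always a power of two.

\begin{definition}[Site]
A \emph{$w$-site} is a pair $(B,T)$, where $B\subseteq V$ is connected and $T\subseteq B$ is a well-linked set of size $w$. \emph{Well-linked} means that for all $A,A'\subseteq T$ with $|A|=|A'|$, not necessarily disjoint, there are $|A|$ disjoint paths from $A$ to $A'$ in $G[B]$. We call $B$ the \emph{body} and the elements of $T$ the \emph{terminals}.
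\end{definition}

Let $Z\subseteq V$ with $|Z|\le w/4$. By Lemma~\ref{lem:heavy}, one component of $G[B\setminus Z]$ contains more than $w/2$ terminals. We denote its vertex set by $B^Z$. Enlarging $Z$ can only shrink $B^Z$.

\begin{definition}[Rank]
Every $w$-site has rank at least $1$. A $w$-site $(B,T)$ has rank at least $b+1$ if, for every $Z$ with $|Z|\le w/4$, there are two $w$-sites of rank at least $b$ whose bodies are disjoint and contained in $B^Z$.

For $H\subseteq V$, let $b_w(H)$ be the largest rank of a $w$-site with body contained in $H$, or $0$ if there is no such site.
\end{definition}

A site of rank $b$ has at least $2^{b-1}$ vertices, so $b_w(V)\le1+\log n$.

\begin{definition}[Routing]
A \emph{routing} $K$ on a site $(B,T)$ assigns to each $u\in T$ a random path in $G[B]$ from $u$ to a terminal. We also write $K$ for the matrix whose entry $K(u,u')$ is the probability that this path ends at $u'$. The \emph{load} at a vertex $v$ is the sum over $u\in T$ of the probability that the path from $u$ contains $v$. The load of $K$ is the maximum over $v$.
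\end{definition}

\subsection{Proof of the treedepth lower bound}

\begin{proof}[Proof of Theorem~\ref{thm:td}]
We will show that for every $w$,
\begin{equation}\label{eq:rankbound}
\RR(G)=\Omega\bigl(b_w(V)\,w^{1/2}\bigr)\qquad\text{and}\qquad\QQ(G)=\Omega\bigl(b_w(V)\,w^{1/3}\bigr).
\end{equation}
This suffices. Indeed, write $\RR=\RR(G)$. By \eqref{eq:rankbound}, there is a constant $C$ with $b_w(V)\le C\RR/\sqrt w$. In particular, $b_w(V)=0$ for $w>(C\RR)^2$. Lemma~\ref{lem:structure} gives
\[
\td(G)\le4\sum_ww\,b_w(V)\le4C\RR\sum_{w\le(C\RR)^2}\sqrt w=O(\RR^2).
\]
In the same way, with $\QQ=\QQ(G)$, we get $\td(G)\le4C\QQ\sum_{w\le(C\QQ)^3}w^{2/3}=O(\QQ^3)$.

For $w<16$, \eqref{eq:rankbound} follows from the $\Omega(\log n)$ term in Theorem~\ref{thm:cong}. So assume $w\ge16$ and $b=b_w(V)\ge1$. Fix an integer $\ell\ge w^{1/3}$.

\paragraph{The staircase.}
On each $w$-site we fix two routings:
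\begin{itemize}
\item The routing $W$ of Lemma~\ref{lem:chain}. It is doubly stochastic, has load $O(1)$, and satisfies $W^t(u,u')\le1/w+O((t+1)^{-4})$. A \emph{move} follows a freshly drawn path of $W$ from the current terminal.
\item The routing $K=K_{\log w}$ of Lemma~\ref{lem:spread}. All its entries equal $1/w$, and its load is $O(\log w)$.
\end{itemize}

The staircase has $b$ \emph{levels} of $\ell$ steps each, so $L=b\ell$. At the start of level $p$, we have a $w$-site $(B_p,T_p)$ of rank at least $b-p+1$ and a set $Z_p$ with $|Z_p|\le w/8$, and the walk is at a vertex of $T_p$. For $p=1$, take any site of rank $b$, any of its terminals, and $Z_1=\emptyset$.

Each of the first $\ell-1$ steps of level $p$ is a single move in $(B_p,T_p)$. The last step begins with $\ell$ further moves. If $p<b$, that step continues as follows.
\begin{enumerate}[(a)]
\item Apply Lemma~\ref{lem:link} to $(B_p,T_p)$ and $Z_p$, with fresh randomness. This gives a site $(B_{p+1},T_{p+1})$ of rank at least $b-p$, a set $Z_{p+1}$, and a path $P_p$ from $T_p$ to $T_{p+1}$.
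\item Walk from the current terminal to the first vertex of $P_p$, along a path of $K$ conditioned to end there. Call this path the \emph{connector}.
\item Walk along $P_p$.
\end{enumerate}
The variable $\xi_i$ records the random choices made in step $i$. Level $p$ stays inside $B_p$, and $B_{p+1}\subseteq B_p^{Z_p}$.

\paragraph{Bounding the profile.}
Fix $v$, a time $j$ with $(p-1)\ell\le j<p\ell$, and $t\le L-j$. Condition on $\cF_j$. This fixes $(B_p,T_p)$, the set $Z_p$, and the current terminal. We bound the probability that $v$ occurs anywhere in a step with index at least $j+t$. This also covers the convention for the final vertex.

\emph{The current level.} Level $p$ contains such a step only if $t\le\ell$. At most $2\ell$ moves of the level remain. Number them from time $j$ onward; only those numbered $t$ or higher are relevant. The $i$-th move starts at any given terminal with probability $O(1/w+i^{-4})$. Since $W$ has load $O(1)$, that move contains $v$ with probability $O(1/w+i^{-4})$. The moves therefore contribute $O(\ell/w+t^{-3})$.

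At least $\ell$ moves are made between time $j$ and the connector, and $\ell^{-4}\le1/w$. So the connector starts at any given terminal with probability $O(1/w)$. Its other end is independent of its start. By Lemma~\ref{lem:link}(i), that end also equals any given terminal with probability $O(1/w)$. Hence the law of the connector is at most a constant times the law of a path of $K$ from a uniform terminal. It contains $v$ with probability $O(\log w/w)=O(\ell/w)$. The path $P_p$ contains $v$ with probability $O(1/w)$. In total, level $p$ contributes $O(\ell/w+t^{-3})$.

\emph{A later level $p'$.} Condition in addition on the triples $(B_i,T_i,Z_i)$ for $i\le p'$. By Lemma~\ref{lem:link}(iii), level $p'$ starts at any given terminal with probability at most $2/w$. Moves preserve this bound, because $W$ is doubly stochastic. The estimates above then show that level $p'$ contains $v$ with probability $O(\ell/w)$. This probability is zero unless $v\in B_{p'}$. The sets $B_i^{Z_i}$ are nested, so Lemma~\ref{lem:link}(ii) gives
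\[
\Pr[v\in B_{p'}\mid\cF_j]\le\Pr\bigl[v\in B_{p'-1}^{Z_{p'-1}}\bigm|\cF_j\bigr]\le2^{-(p'-1-p)}.
\]
Thus level $p'$ contributes $O(2^{-(p'-p)}\ell/w)$.

A level $p'\ge p$ has a step with index at least $j+t$ only if $p'-p\ge t/\ell-1$. Summing over these levels gives
\[
h(t)=O\Bigl(t^{-3}+\frac\ell w\,2^{-t/\ell}\Bigr).
\]

\paragraph{Invoking Corollary~\ref{cor:method}.}
We obtain
\[
\RR(G)=\Omega\Bigl(\frac{b\ell}{1+\ell^2/w}\Bigr)\qquad\text{and}\qquad\QQ(G)=\Omega\Bigl(\frac{b\ell}{\sqrt{1+\ell^3/w}}\Bigr).
\]
Taking $\ell=\lceil w^{1/2}\rceil$ and $\ell=\lceil w^{1/3}\rceil$, respectively, proves \eqref{eq:rankbound}.
\end{proof}

\subsection{Helper lemmas: sites and treedepth}

\begin{lemma}\label{lem:heavy}
If $(B,T)$ is a $w$-site and $|Z|\le w/4$, then some component of $G[B\setminus Z]$ contains more than $w/2$ terminals.
\end{lemma}
\begin{proof}
If $w<4$, then $Z$ is empty. Let $w\ge4$ and suppose the claim fails. Partition $T$ according to the components, with each terminal in $Z$ forming its own class. Every class has size at most $w/2$.

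Some union $A$ of classes satisfies $w/3\le|A|\le2w/3$: take a class of size at least $w/3$ if there is one, and otherwise add classes until the size reaches $w/3$. There are at least $w/3$ disjoint paths from $A$ to $T\setminus A$ in $G[B]$, and each of them meets $Z$. This contradicts $|Z|\le w/4$.
\end{proof}

The next lemma is Reed's argument \cite{Ree97}, in the form we need.

\begin{lemma}\label{lem:bramble}
Let $B$ be connected. Let $\cB$ be a family of pairwise intersecting connected subsets of $B$, such that no set of fewer than $w$ vertices meets all its members. Then there is a $w$-site $(B,T)$ such that $B^Z$ contains a member of $\cB$ whenever $|Z|\le w/4$.
\end{lemma}
\begin{proof}
Deleting a member lowers the minimum size of a hitting set by at most one. We may therefore pass to a subfamily for which this size is exactly $w$. Let $T$ be a hitting set of size $w$.

Let $|Z|<w$. Some members avoid $Z$, and they all lie in a single component $X$ of $G[B\setminus Z]$. The set $Z\cup(T\cap X)$ meets every member, so
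\begin{equation}\label{eq:reed}
|T\setminus X|\le|Z|.
\end{equation}
If $A,A'\subseteq T$ and $|Z|<|A|=|A'|$, then \eqref{eq:reed} shows that both $A$ and $A'$ meet $X$. So $Z$ does not separate them, and $T$ is well-linked by Menger's theorem. If $|Z|\le w/4$, then \eqref{eq:reed} shows that $X=B^Z$.
\end{proof}

\begin{lemma}\label{lem:structure}
Every connected set $H\subseteq V$ satisfies $\td(H)\le4\Psi(H)$, where $\Psi(H)=\sum_ww\,b_w(H)$.
\end{lemma}
\begin{proof}
We use induction on $|H|$. Let $t=\td(H)$. Call $w$ \emph{good} if $t\ge2w-1$ and there is a connected set $B\subseteq H$ such that
\begin{itemize}
\item $\td(B)\ge t-w+1$, and
\item any two connected subsets of $B$ of treedepth at least $t-2w+2$ intersect.
\end{itemize}
The value $w=1$ is good with $B=H$, since every subset of treedepth $t$ contains the root of an optimal elimination tree of $H$.

Let $w$ be the largest good value, with witness $B$. Let $\cB$ be the family of connected subsets of $B$ of treedepth at least $t-2w+2$. If $|Z|\le w-1$, then $\td(B\setminus Z)\ge t-2w+2\ge1$, so some member of $\cB$ avoids $Z$. Lemma~\ref{lem:bramble} gives a $w$-site $(B,T)$ with
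\[
\td(B^Z)\ge t-2w+2\qquad\text{whenever }|Z|\le w/4.
\]
In particular $b_w(H)\ge1$. If $t\le4w$, we are done.

Assume $t>4w$, and let $|Z|\le w/4$. The set $B^Z$ satisfies the first condition above for the value $2w$. Since $2w$ is not good, it violates the second. So $B^Z$ contains two disjoint connected sets $H_1^Z$ and $H_2^Z$, each of treedepth at least $t-4w+2$.

If $b_w(H_i^Z)=b_w(H)$ for all $Z$ and $i$, then $(B,T)$ has rank at least $b_w(H)+1$, which is impossible. Hence one of these sets, say $H'$, has $b_w(H')\le b_w(H)-1$. Every term of $\Psi$ is monotone under inclusion, and $H'$ is a proper subset of $H$. By induction,
\[
4\Psi(H)\ge4\Psi(H')+4w\ge\td(H')+4w\ge t.\qedhere
\]
\end{proof}

\subsection{Helper lemmas: walking inside a site}

\begin{lemma}\label{lem:spread}
Let $(B,T)$ be a $w$-site, and let $r$ be an integer with $4\le r\le\log w$. There is a routing $K_r$ of load at most $42r$ whose matrix is doubly stochastic with entries at most $2^{-r}$.
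\end{lemma}
\begin{proof}
Put $m=2^r$. The routings whose matrices are doubly stochastic with entries at most $1/m$ form a nonempty polytope. The load at each vertex is a linear function on this polytope. By the minimax theorem, it suffices to find, for each probability vector $\alpha$ on $B$, one such routing whose $\alpha$-average load is at most $42r$.

Give the edge $xy$ length $(\alpha(x)+\alpha(y))/2$, and let $d_\alpha$ be the resulting shortest path pseudometric on $G[B]$. If we route a doubly stochastic matrix $K$ along shortest paths, the $\alpha$-average load is at most
\begin{equation}\label{eq:avgload}
1+\sum_{u,u'\in T}K(u,u')\,d_\alpha(u,u').
\end{equation}
Here the term $1$ accounts for the ends of the paths. Disjoint paths have total length at most $1$. So for all $A,A'\subseteq T$ of equal size, there is a bijection $\pi:A\to A'$ with
\begin{equation}\label{eq:match}
\sum_{u\in A}d_\alpha(u,\pi(u))\le1.
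\end{equation}

\paragraph{Finding a dense ball.}
Let $\eta=16/w$. We claim that every $U\subseteq T$ with $|U|\ge w/2$ has at least $m/16$ points in some ball of radius $r\eta$.

Suppose not. Repeat the following until no point of $U$ remains. Pick a remaining point $u$, and let $n_i$ be the number of remaining points within distance $i\eta$ of $u$. Since $n_0\ge1$ and $n_r<2^r$, there is an $i<r$ with $n_{i+1}\le2n_i$. Declare the $n_i$ points within distance $i\eta$ to be a cluster, and remove all $n_{i+1}$ points within distance $(i+1)\eta$.

The clusters contain at least $w/4$ points in total. Each has fewer than $w/16$ points, and distinct clusters are at distance more than $\eta$. Collect clusters until their total size reaches $w/16$. This uses fewer than $w/8$ points, so the other clusters contain at least $w/8$. We obtain two sets of size $w/16$ at distance more than $\eta$. This contradicts \eqref{eq:match} and proves the claim.

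\paragraph{Grouping the terminals.}
Apply the claim $w/m$ times, each time to the terminals not yet used. This gives $w/m$ disjoint \emph{cores}, each of size $m/16$ and diameter at most $2r\eta$. Their union $A'$ has size $w/16$.

Split $T$ into $16$ sets of size $w/16$, and match each of them to $A'$ using \eqref{eq:match}. We get a $16$-to-$1$ map $\pi:T\to A'$ with $\sum_ud_\alpha(u,\pi(u))\le16$. The preimages of the cores partition $T$ into groups of size $m$.

Set $K(u,u')=1/m$ when $u$ and $u'$ are in the same group, and $K(u,u')=0$ otherwise. By the triangle inequality, \eqref{eq:avgload} is at most
\[
1+2\cdot16+w\cdot2r\eta=33+32r\le42r.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:chain}
Every $w$-site with $w\ge16$ has a routing $W$ of load at most $15$ whose matrix is doubly stochastic and satisfies
\[
W^t(u,u')\le\frac1w+16\cdot2^{-t^{1/4}}=\frac1w+O\bigl((t+1)^{-4}\bigr)\qquad\text{for all }t\ge0.
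\]
\end{lemma}
\begin{proof}
For each $4\le r\le\log w$, use $K_r$ with probability $r^{-3}$. With the remaining probability, use the one-vertex path. The matrix is doubly stochastic, and the load is at most $1+42\sum_{r\ge4}r^{-2}\le15$.

Expand $W^t$ as a mixture of products of the matrices $K_r$ and the identity. Multiplying on either side by a doubly stochastic matrix does not increase the largest entry. So any product that contains $K_r$ has entries at most $2^{-r}$. The products that do not contain $K_r$ have total weight $(1-r^{-3})^t$. Hence
\[
W^t(u,u')\le2^{-r}+e^{-t/r^3}\qquad\text{for each }4\le r\le\log w.
\]
For $t\ge256$, take $r=\min\{\lfloor t^{1/4}\rfloor,\log w\}$ to get the bound $1/w+3\cdot2^{-t^{1/4}}$. For $t<256$, the stated bound exceeds $1$.
\end{proof}

\subsection{Helper lemmas: passing to the next site}

The sites of lower rank may lie behind small cuts. In that case we need many of them to carry a flow of order $w$, and we trim them to make them disjoint.

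\begin{lemma}\label{lem:link}
Let $(B,T)$ be a $w$-site of rank at least $b+1$, where $b\ge1$, and let $|Z|\le w/8$. There is a joint distribution of
\begin{itemize}
\item a $w$-site $(B',T')$ of rank at least $b$ with $B'\subseteq B^Z$,
\item a set $Z'$ with $|Z'|\le w/8$, and
\item a path $P$ in $G[B]$ from $T$ to $T'$,
\end{itemize}
such that for every vertex $v$:
\begin{enumerate}[(i)]
\item $\Pr[v\in P]\le24/w$;
\item $\Pr[v\in(B')^{Z'}]\le1/2$;
\item $\Pr[P\text{ ends at }v\mid B',T',Z']\le2/w$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\rho$ be the rank function from Fact~\ref{fact:gammoid}, and put $\lambda=w/24$. For $x\in\mathbb R_{\ge0}^B$, write $x(S)=\sum_{v\in S}x(v)$ and $|x|=x(B)$.

Call $x$ \emph{feasible} if $x(S)\le\rho(S)$ for all $S\subseteq B$. By Fact~\ref{fact:gammoid}, a feasible $x$ has a \emph{flow}. This is a nonnegative weighting of the paths of $G[B]$ that start in $T$, with total weight $x(v)$ ending at each $v$ and total weight at most $1$ through each vertex.

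\paragraph{Tight sets.}
Let $x$ be feasible. Call $S$ \emph{tight} if $x(S)=\rho(S)$. By submodularity, a union of tight sets is tight, so there is a largest tight set $F(x)$. If $x'\ge x$ is also feasible, then $F(x)\subseteq F(x')$.

Let $Y(x)$ be a smallest set that meets every path from $T$ to $F(x)$ in $G[B]$. Then $|Y(x)|=x(F(x))\le|x|$. Moreover,
\begin{equation}\label{eq:flat}
F(x)=\{v\in B:\text{every path from $T$ to $v$ in $G[B]$ meets }Y(x)\}.
\end{equation}
Indeed, the set $F'$ on the right contains $F(x)$. It satisfies $\rho(F')\le|Y(x)|=x(F(x))\le x(F')$, so it is tight.

A \emph{candidate} is a $w$-site of rank at least $b$ with body contained in $B^Z$. A vector $y\ge0$ is \emph{even} for a candidate if it is supported on that candidate's terminals and $y(v)\le2|y|/w$ for all $v$. These vectors form a closed convex cone. A candidate is \emph{wide} if it has a feasible even vector $y$ with $|y|=\lambda$.

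\paragraph{Case 1: two wide candidates have disjoint bodies.}
Choose one of the two uniformly, and put $Z'=\emptyset$. Draw $P$ from the flow of its vector $y$, with probability proportional to weight. Then (i) holds because $1/\lambda=24/w$, (ii) holds by disjointness, and (iii) holds by evenness.

\paragraph{Case 2: no two wide candidates have disjoint bodies.}
We construct feasible vectors $0=x_0\le x_1\le\cdots$. Write $F_i=F(x_i)$ and $Y_i=Y(x_i)$.

Suppose $|x_{i-1}|<2\lambda$. Then $|Z\cup Y_{i-1}|\le5\lambda\le w/4$. By the definition of rank, $B^{Z\cup Y_{i-1}}$ contains two candidates with disjoint bodies. Let $(B_i,T_i)$ be one of them that is not wide. The set $B^{Z\cup Y_{i-1}}$ is connected, meets $T$, and avoids $Y_{i-1}$. By \eqref{eq:flat}, $B_i\cap F_{i-1}=\emptyset$.

Among the even vectors $y$ for $(B_i,T_i)$ such that $x_{i-1}+y$ is feasible, let $y_i$ maximize $|y|$. Put $x_i=x_{i-1}+y_i$. We have $|y_i|<\lambda$, since otherwise scaling $y_i$ down would show that the candidate is wide. Hence $|Y_i|\le|x_i|<3\lambda=w/8$.

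We claim that $|T_i\cap F_i|>w/2$. If not, the indicator vector of $T_i\setminus F_i$ is even. No tight set of $x_i$ meets its support. So a small multiple of it could be added to $y_i$, contradicting maximality.

The set $B_i^{Y_i}$ also contains more than half of $T_i$, and therefore meets $F_i$. It is connected and avoids $Y_i$, so by \eqref{eq:flat} it is contained in $F_i$. We have shown that
\begin{equation}\label{eq:disjoint}
\emptyset\ne B_i^{Y_i}\subseteq F_i\setminus F_{i-1}.
\end{equation}
The sets $F_i$ thus grow strictly, and the construction stops at some $x_m$ with $|x_m|\ge2\lambda$.

Now choose $i\in[m]$ with probability $|y_i|/|x_m|$, which is at most $1/2$. Set $(B',T',Z')=(B_i,T_i,Y_i)$. Next choose a terminal $u\in T_i$ with probability $y_i(u)/|y_i|$. Finally, draw $P$ from the paths of the flow of $x_m$ that end at $u$, with probability proportional to weight.

Overall, $u$ is chosen with probability $x_m(u)/|x_m|$. So each path is chosen with probability equal to its weight divided by $|x_m|$, which gives (i). By \eqref{eq:disjoint}, the sets $B_i^{Y_i}$ are pairwise disjoint, which gives (ii). Evenness of $y_i$ gives (iii).
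\end{proof}

\subsection{Corollaries for separation number, expansion, and Cayley graphs}

\begin{lemma}\label{lem:sep}
We have $s\le\td(G)$. If $G$ is a $\beta$-expander, then $s\ge\beta n/(4\Delta)$.
\end{lemma}
\begin{proof}
Let $H\subseteq V$ with $|H|\ge2$. In an optimal elimination tree of $G$, take a lowest vertex whose subtree contains more than half of $H$. Let $X$ consist of this vertex and its ancestors. Then $|X|\le\td(G)$, and each component of $G-X$ contains at most half of $H$.

Suppose $|H\setminus X|\ge|H|/4$. Collect the intersections of $H$ with the components until their union $A$ has size at least $|H|/4$. Then $|A|\le3|H|/4$ and $\delta_H(A)\subseteq X$. If instead $|H\setminus X|<|H|/4$, then every admissible $A$ has $|\delta_H(A)|\le3|H|/4<|X|$. This proves the first claim.

For the second claim, take $H=V$. At least $\beta n/4$ edges leave any admissible $A$, so $|\delta_V(A)|\ge\beta n/(4\Delta)$.
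\end{proof}

Corollary~\ref{cor:sep} and the first half of Corollary~\ref{cor:more} follow from Theorem~\ref{thm:td} and Lemma~\ref{lem:sep}. The second half of Corollary~\ref{cor:more} follows from Theorem~\ref{thm:cong} and Fact~\ref{fact:cong}.

\subsection{The relations between the three models}

The next lemma adapts the adversary and the divide and conquer algorithm of \cite{LTT89} to treedepth.

\begin{lemma}\label{lem:det}
We have $\td(G)-1\le\DD(G)\le2\,\td(G)+2\Delta(1+\log n)$.
\end{lemma}
\begin{proof}
\emph{Upper bound.} Fix an optimal elimination tree, and let $V_u$ be the vertex set of the subtree rooted at $u$. For each internal vertex, call one child with a largest subtree \emph{heavy}.

The algorithm maintains a vertex $u$, initially the root. After each round, all proper ancestors of $u$ have been queried, and the least value seen so far is attained in $V_u$. A round proceeds as follows.
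\begin{enumerate}[(a)]
\item Let $P$ consist of the first $\Delta$ vertices of the path that starts at $u$ and follows heavy children, or of the whole path if it is shorter. Query $P$.
\item Let $z\in V_u$ be a queried vertex with the least value seen so far. Query its neighbours. If none is smaller, output $z$.
\item Otherwise, let $z'$ be a smallest neighbour of $z$. Its value is below all values seen before (b). So $z'$ is neither in $P$ nor a proper ancestor of $u$. Since $z'$ is an ancestor or a descendant of $z$, it lies in $V_u\setminus P$. Replace $u$ by the highest vertex of $V_u\setminus P$ whose subtree contains $z'$.
\end{enumerate}
This preserves the invariant and costs at most $2\Delta$ queries. If the new vertex $u$ is a heavy child, its depth has increased by $\Delta$. Otherwise $|V_u|$ has at least halved. There are therefore at most $1+\log n+\td(G)/\Delta$ rounds.

\emph{Lower bound.} The adversary keeps a connected set $H$, initially $V$, and has fixed the values outside $H$. Suppose the $i$-th query that falls in the current set is at $v$. The adversary picks a component $H'$ of $G[H\setminus\{v\}]$ of largest treedepth. It sets $f(u)=-in+\dist_{G[H]}(u,v)$ for $u\in H\setminus H'$, and replaces $H$ by $H'$.

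At any time, and for any $z\in H$, the function can be completed on $H$ as $\dist_{G[H]}(\cdot,z)$ minus a large constant. This makes $z$ the only local minimum. So the algorithm cannot stop while $|H|\ge2$. Each query lowers $\td(H)$ by at most one.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:relation}]
By Lemma~\ref{lem:det}, $\DD(G)=O(\td(G)+\Delta\log n)$. Theorem~\ref{thm:td}, Fact~\ref{fact:upper}, and Theorem~\ref{thm:cong} give, respectively,
\begin{align*}
\td(G)&=O(\RR(G)^2),&\Delta&=O(\RR(G)),&\log n&=O(\RR(G)),\\
\td(G)&=O(\QQ(G)^3),&\Delta&=O(\QQ(G)^2),&\log n&=O(\QQ(G)).
\end{align*}
Hence $\DD(G)=O(\RR(G)^2)$ and $\DD(G)=O(\QQ(G)^3)$.

On a constant degree regular expander, Lemmas~\ref{lem:sep} and~\ref{lem:det} give $\DD(G)=\Theta(n)$. Theorem~\ref{thm:exp} gives $\RR(G)=\Theta(n^{1/2})$ and $\QQ(G)=\Theta(n^{1/3})$. So both relations are tight.
\end{proof}

\end{document}
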